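\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\tq}{\ge_T}
\newcommand{\te}{=_T}
\newcommand{\h}{\mathop{\mathrm{ht}}}
\newcommand{\res}{{\restriction}}
\newcommand{\fin}{[\omega_1]^{<\omega}}

\title{Tukey Order, Calibres and the Number of Cofinal Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two directed sets have the same \emph{cofinal type} if each can be mapped to the other so that cofinal sets go to cofinal sets. Tukey found five cofinal types of size at most $\aleph_1$, and asked whether there are more. By work of Todorcevic there may be exactly five, and there may be $2^{\aleph_1}$. Here intermediate values are shown to occur. For each cardinal $\kappa$ with $6 \le \kappa \le \aleph_1$ it is consistent, relative to ZFC alone, that $2^{\aleph_1}=\aleph_2$ and there are exactly $\kappa$ cofinal types of size at most $\aleph_1$. In each model the types are classified. The same classification holds for $\mathcal{K}(X)$, the compact subsets of $X$, where $X$ is locally compact of weight at most $\aleph_1$.
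\end{abstract}

\maketitle

\section{Introduction}
For directed sets $P$ and $Q$, write $P \tq Q$ if some map from $P$ to $Q$ takes every cofinal subset of $P$ to a cofinal subset of $Q$. Write $P \te Q$ if also $Q \tq P$. The classes of $\te$ are the \emph{cofinal types}. Tukey \cite{Tukey}, who introduced them to compare the index sets of nets, showed that
\[ 1, \qquad \omega, \qquad \omega_1, \qquad \omega\times\omega_1 \qquad \text{and} \qquad \fin \]
have distinct types, and asked if there are any others of size at most $\aleph_1$. Any other must lie strictly between $\omega \times \omega_1$ and $\fin$. In particular it must have \emph{calibre $(\omega_1,\omega)$}: each of its uncountable subsets contains an infinite bounded set.

Isbell \cite{Isb1,Isb2} showed that the Continuum Hypothesis, CH, yields further types. Todorcevic \cite{Tod} (see also \cite{DSW}) then proved that under CH there are $2^{\aleph_1}$ of them, the largest conceivable number, and that it is also consistent that Tukey's five are the only ones. Raghavan and Todorcevic \cite{RT} later found a cardinal invariant which decides, under the P-ideal dichotomy, whether there are more than five.

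Topology is a rich source of additional types. Let $\K(X)$ be the compact subsets of a space $X$ under inclusion. If $M$ is separable metrizable then $\K(M)$ has calibre $(\omega_1,\omega)$. Gartside and Mamatelashvili \cite{GM2}, in their study of calibres and of the initial structure of the $\K(M)$'s, proved that $\omega_1 \times \omega^\omega \le_T \K(\Q) \le_T \omega^\omega \times \fin$. When $\mathfrak{d}=\aleph_1$, both $\omega^\omega$ and $\K(\Q)$ fall strictly between $\omega\times\omega_1$ and $\fin$. Under CH so does an antichain of $2^{\aleph_1}$ many $\K(M)$'s \cite{GM1}. To our knowledge, five and $2^{\aleph_1}$ are the only values which the number of types has been shown to take. This suggests a dichotomy: perhaps one additional type always generates $2^{\aleph_1}$ others, or at least infinitely many.

We show that there is no such dichotomy. There can be exactly six cofinal types of size at most $\aleph_1$, or exactly $n$ for any finite $n \ge 6$, or exactly $\aleph_0$, or exactly $\aleph_1$ (Corollary~\ref{count}). No large cardinals are needed, and $2^{\aleph_1}=\aleph_2$ in all the models. Together with Todorcevic's theorems, this determines all possible values for the number of types when $2^{\aleph_1}=\aleph_2$. The count comes from a classification (Theorem~\ref{main}). In the model with $n+5$ types, for example, they are $1$, $\omega$, $\omega_1$ and a chain
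\[ \omega \times \omega_1 <_T E_1 <_T \cdots <_T E_n <_T \fin . \]
We do not know whether the types above $\omega\times\omega_1$ can be finite in number without forming a chain, and we do not treat $2^{\aleph_1}>\aleph_2$.

The argument has two parts. In the first (Section~\ref{Chain}) we obtain the $E_\xi$'s by ordering a coherent Suslin tree pointwise on larger and larger sets of co-ordinates. We isolate a reflection property of these orders which is weaker than the Suslin property, and show that it converts a failure of Tukey reducibility into the freedom to avoid any given bounded set. In the second part (Section~\ref{Struct}) we use this freedom to force $E_\xi \le_T D$, whenever $D$ is not already accounted for by the earlier members of the chain, while keeping the $E_\xi$'s distinct.

Several tools are borrowed. Models as side conditions, and their arrangement in matrices to secure the $\aleph_2$-chain condition, are due to Todorcevic (see \cite{Tod,KT}). Our forcing for the top type, $\fin$, is a variant of his. The level by level requirement in our forcing for the other types is modelled on Abraham and Shelah's club isomorphisms of Aronszajn trees \cite{AS}. The iteration lemma adapts Miyamoto's preservation of Suslin trees \cite{Miy}. Orders with Suslin-like properties close to our reflection property appear in \cite{RY,BC}.

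\section{Tukey Preliminaries}
Our directed sets are non-empty, reflexive and transitive, but need not be antisymmetric. A map between directed sets is a \emph{Tukey map} if the preimage of every bounded set is bounded. There is a Tukey map from $D$ to $P$ if and only if $D \le_T P$, and every directed set is Tukey equivalent to each of its cofinal subsets. The next lemma is standard (see \cite{Tod,GM2}).

\begin{lemma}\label{basic}
Let $D$ be a directed set of cofinality at most $\aleph_1$.

(1) $D \le_T \fin$, and $D \te \fin$ if and only if $D$ does not have calibre $(\omega_1,\omega)$.

(2) Either $D$ is Tukey equivalent to one of $1$, $\omega$ and $\omega_1$, or $D \tq \omega \times \omega_1$.
\end{lemma}

Let $D$ and $P$ be directed. Call a subset $Y$ of $D$ \emph{$P$-small} if there is a map $g : Y \to P$ such that $\{d \in Y : g(d) \le p\}$ is bounded in $D$ for every $p$ in $P$. This is the Tukey map form of the relative order $P \tq (Y,D)$ of \cite{GM1,GM2}. In particular $D \le_T P$ if and only if $D$ itself is $P$-small.

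\begin{lemma}\label{small}
(1) If $P \le_T Q$ then $P$-small sets are $Q$-small.

(2) Subsets and downward closures of $P$-small sets are $P$-small.

(3) If $P \tq \omega$ then a countable union of $P$-small sets is $P$-small.

(4) If $P \tq \omega_1$, $|Y| \le \aleph_1$, and all countable subsets of $Y$ are bounded in $D$, then $Y$ is $P$-small.
\end{lemma}
\begin{proof}
For (1) compose with a Tukey map. For (2) send $d$ to $g(y)$, where $y$ is any member of $Y$ above $d$. For (3) let the sets be $Y_n$, which we may take disjoint, with maps $g_n$. Fix a Tukey map $n \mapsto p_n$ from $\omega$ to $P$, and send $d$ in $Y_n$ to an upper bound of $g_n(d)$ and $p_n$. For (4) note that any injection of $Y$ into $\omega_1$ shows that $Y$ is $\omega_1$-small.
\end{proof}

\begin{lemma}\label{coarser}
If $D \le_T (P,\le)$ then there is a directed order $\preceq$ on $P$, extending $\le$, such that $(P,\preceq) \te D$.
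\end{lemma}
\begin{proof}
Fix a Tukey map $g : D \to P$. Let $U(p)$ be the set of upper bounds of $\{d : g(d) \le p\}$, and pick $b(p)$ in $U(p)$. Declare $p \preceq q$ if $U(q) \subseteq U(p)$. This extends $\le$. Note that every member of $U(g(d))$ is above $d$. Hence $b(p) \le d$ implies $p \preceq g(d)$, while $g(d) \preceq p$ implies $d \le b(p)$. So $b : (P,\preceq) \to D$ and $g : D \to (P,\preceq)$ are Tukey maps.
\end{proof}

\section{A Chain of Directed Sets}\label{Chain}

\subsection{The Directed Sets $E_\xi$}
By a \emph{coherent tree} we mean a set $S$ of functions $t : \alpha \to 2$, where the \emph{height} $\alpha=\h(t)$ is a countable ordinal, with the following properties. Every countable height occurs, $S$ is closed under restrictions and finite changes, and any two members of $S$ differ at only finitely many points of their common domain. So there are only countably many nodes of each height. Under $\diamondsuit$ there is a coherent tree which is Suslin when ordered by extension (see \cite{DJ,Lar}; if the tree is given with values in $\omega$, reduce modulo $2$).

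Fix a coherent tree $S$. It will be assumed Suslin only when we say so. After adding a fixed function modulo $2$, we may suppose that each node takes the value $1$ only finitely often on $\omega$. Fix a node $t_\alpha$ of each height $\alpha$. Fix also an ordinal $\eta$ with $1 \le \eta \le \omega_1$, and an increasing sequence $(B_\xi)_{\xi \le \eta}$ of sets such that $B_0=\omega$, $B_\eta=\omega_1$, and $B_{\xi+1} \setminus B_\xi$ is uncountable for all $\xi<\eta$. For $\xi \le \eta$ define
\[ s \le_\xi t \iff \h(s) \le \h(t) \text{ and } s(\alpha) \le t(\alpha) \text{ for all } \alpha \in B_\xi \cap \h(s). \]
Set $E_\xi=(S,\le_\xi)$ and $E_{\eta+1}=\fin$. We write $\le$ for $\le_\eta$, and never use this symbol for the tree order.

By coherence $\le$ is directed. Each $\le_\xi$ extends $\le$, so it is directed too. If $\zeta \le \xi \le \eta$ then the identity map witnesses $E_\xi \tq E_\zeta$. A subset of $E_0$ is bounded exactly when its heights are bounded in $\omega_1$ and the natural numbers at which its members take the value $1$ are bounded in $\omega$. It follows that $E_0 \te \omega \times \omega_1$. We abbreviate `$E_\zeta$-small' to \emph{$\zeta$-small}. All parts of Lemma~\ref{small} apply to this notion.

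Put $t \res \gamma = t$ when $\gamma \ge \h(t)$. Orders and restrictions are applied to tuples co-ordinatewise. We frequently use that if $\h(s) \le \gamma$, then $s \le_\xi t$ if and only if $s \le_\xi t \res \gamma$.

\subsection{Reflection}
Say that a subset $X$ of $S^m$ is \emph{based below $\gamma$} if for each $u$ in $X$ there is a $u' \le u$ in $X$ whose co-ordinates all have height less than $\gamma$. Our reflection property is:
\begin{equation}
\text{for each finite $m$, every subset of $S^m$ is based below some } \gamma<\omega_1. \tag{R}
\end{equation}

A \emph{model} is a countable $N \prec H(\theta)$, for some regular $\theta \ge \omega_2$, which contains $S$, $(t_\alpha)_{\alpha<\omega_1}$ and $(B_\xi)_{\xi\le\eta}$. Its \emph{level} is $\delta_N=N \cap \omega_1$. Note that $N \cap S$ consists of all nodes of height less than $\delta_N$. Under (R), each subset of $S^m$ belonging to $N$ is based below some $\gamma<\delta_N$.

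Let $D \in N$ be a directed set on $S$ (that is, with underlying set $S$). A node $d$ is \emph{$\zeta$-generic over $N$ in $D$} if it lies in no $\zeta$-small subset of $D$ which belongs to $N$. By Lemma~\ref{small}, such a $d$ is $\zeta'$-generic for all $\zeta' \le \zeta$, and is not below any member of $D \cap N$.

\begin{lemma}\label{cal}
Assume (R). Then $E_\eta$ has calibre $(\omega_1,\omega)$.
\end{lemma}
\begin{proof}
Given an uncountable $X \subseteq S$, take a model $N$ containing $X$, and $u$ in $X \setminus N$. For each $\gamma<\delta_N$ apply (R) to $\{s \in X : \h(s)>\gamma\}$. This gives members of $X \cap N$ below $u$ whose heights are cofinal in $\delta_N$.
\end{proof}

The next lemma links (R) to the Tukey order. Its proof depends on coherence.

\begin{lemma}\label{key}
Assume (R). Let $N$ be a model containing $\zeta \le \eta$, a directed set $D$ on $S$, and a set $X \subseteq S \times S^m$. For $b$ in $S^m$ put
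\[ X[b]=\{z : (z,b') \in X \text{ for some } b' \le_\zeta b\}. \]
If $(d,a) \in X$, and $d$ is $\zeta$-generic over $N$ in $D$, then $X[a]$ has a countable subset which is unbounded in $D$.
\end{lemma}
\begin{proof}
Let $W$ be the set of all $b$ such that every countable subset of $X[b]$ is bounded. Then $W \in N$. Suppose, for a contradiction, that $a \in W$. For $k \ge 1$ let $T_k \subseteq S^{mk}$ be the set of $k$-tuples from $W$ which have no $\le$-upper bound in $W$. Pick $\gamma<\delta_N$ so that every $T_k$ is based below $\gamma$. Set
\[ W'=\{b \in W : b \res \gamma=a \res \gamma, \text{ and } b_l=a_l \text{ whenever } a_l \in N\}. \]
Then $a \in W' \in N$. Every finite subset of $W'$ has a $\le$-upper bound in $W$. Otherwise it gives a member of some $T_k$, and below this is a member of $T_k$ with all heights less than $\gamma$. But the latter has the upper bound $a$.

We claim that every $\le_\zeta$-bounded subset $A$ of $W'$ has a $\le_\zeta$-upper bound in $W$. Let $t$ be a node $\le_\zeta$-above all co-ordinates of all members of $A$. Take any $l$ with $a_l \notin N$. By elementarity $\{\h(b_l) : b \in W'\}$ is unbounded in $\omega_1$, so we can select $b$ in $W'$ with $\h(b_l) \ge \h(t)$. There are only finitely many $\alpha$ with $t(\alpha)=1$ and $b_l(\alpha)=0$. For each of them select, if possible, a $c$ in $A$ with $c_l(\alpha)=1$. Do this for every such $l$. Then any $\le$-upper bound in $W$ for $a$ and the finitely many selected tuples is a $\le_\zeta$-upper bound for $A$.

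Now let $Y=\{z : (z,b) \in X \text{ for some } b \in W'\}$, so $d \in Y \in N$. List $Y$ as $z_\alpha$, for $\alpha<|Y|$, with witnesses $b^\alpha$ in $W'$. Let $g(z_\alpha)$ be a node of height at least $\alpha$ which is $\le$-above all co-ordinates of $b^\alpha$. For any $t$, the set $\{z \in Y: g(z) \le_\zeta t\}$ is countable, and by the claim it is contained in $X[b]$ for some $b$ in $W$. So it is bounded. Thus $Y$ is $\zeta$-small, contradicting the genericity of $d$.
\end{proof}

We need two versions for several generic nodes at once. In the first the directed sets are arbitrary, but the nodes are separated by models.

\begin{lemma}\label{sep}
Assume (R). Let $N$ be a model containing $\zeta \le \eta$, directed sets $D_1, \ldots, D_k$ on $S$, and a set $X \subseteq S^k \times S^m$. Let $(d_1, \ldots, d_k,a) \in X$. Suppose each $d_i$ is $\zeta$-generic in $D_i$ over a model $N_i \supseteq N \cup \{d_1, \ldots, d_{i-1}\}$.

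Then for any nodes $y_1, \ldots, y_k$ there is a $(d_1', \ldots, d_k',a')$ in $X \cap N$ such that $a' \le_\zeta a$ and, for each $i$, $d_i'$ is not below $y_i$ in $D_i$.
\end{lemma}
\begin{proof}
We use induction on $k$. The case $k=0$ follows from (R). For $k>0$ let $X'$ consist of all $(z_1, \ldots, z_{k-1},b)$ for which
\[ \{z : (z_1, \ldots, z_{k-1},z,b') \in X \text{ for some } b' \le_\zeta b\} \]
has a countable subset unbounded in $D_k$. Then $X' \in N$. Lemma~\ref{key}, applied in $N_k$ to a section of $X$, shows that $(d_1, \ldots, d_{k-1},a) \in X'$. Let $(d_1', \ldots, d_{k-1}',b)$ in $X' \cap N$ be given by the inductive hypothesis. The associated countable unbounded set can be taken in $N$. Pick $d_k'$ in it which is not below $y_k$, and let $a' \le_\zeta b$ be the corresponding tuple. Both are in $N$.
\end{proof}

In the second version the orders extend $\le$, and we obtain more. For a directed set $(S,\preceq)$ and $\gamma \le \omega_1$ define
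\[ d \preceq^\gamma \bar d \iff \text{every } z \preceq d \text{ with } \h(z)<\gamma \text{ satisfies } z \preceq \bar d. \]
A $z$ for which this fails is a \emph{witness} to $d \not\preceq^\gamma \bar d$. It remains a witness for all larger $\gamma$. If $\h(d)<\gamma$ then $d \preceq^\gamma \bar d$ just says $d \preceq \bar d$.

\begin{lemma}\label{two}
Assume (R). Let $N$ be a model containing $\zeta \le \eta$ and $X \subseteq S^m$. Let $u \in X$, with $\h(u_0)=\delta_N$. Let $I, J \subseteq m$, and for $i$ in $I \cup J$ let $D_i=(S,\preceq_i)$ be a directed set in $N$ whose order extends $\le$. Suppose $u_i$ is $\zeta$-generic over $N$ in $D_i$ for $i \in I$, and $0$-generic over $N$ in $D_i$ for $i \in J$.

Then for each node $y$ there is a $v$ in $X \cap N$ such that, with $\delta'=\h(v_0)$,

(1) $v \le_\zeta u$,

(2) $v_i \not\preceq_i^{\delta'} y$ for all $i \in I$, and

(3) $u_i \not\preceq_i^{\delta'} v_l$ for all $i \in J$ and $l<m$.
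\end{lemma}
\begin{proof}
Steps 1 to 3 are proved for every $X$ in $N$ which contains $u$.

\smallskip
{\sl Step 1: for each $i \in I$ and each $y$ there is a $w \le_\zeta u$ in $X$ with $w_i \not\preceq_i^{\h(w_0)} y$.}
Let
\[ C=\{(z,w) : w \in X, \ z \le w_i \text{ and } \h(z)<\h(w_0)\}. \]
Let $U$ be the set of $b$ for which $C[b]$ is unbounded in $D_i$. Pick $\gamma<\delta_N$ so that $U$ is based below $\gamma$, and put $X'=\{w \in X : w \res \gamma=u \res \gamma\}$. Note $X' \in N$.

There is a $w^*$ in $X'$ with $(u_i,w^*) \in C$. If not, (R) gives a $u' \le u$ in $X' \cap N$ such that $(u_i',w^*) \notin C$ for all $w^*$ in $X'$. But $u \in X'$ and $(u_i',u) \in C$.

By Lemma~\ref{key}, $w^* \in U$. Take $b \le w^*$ in $U$ with all heights less than $\gamma$. Then $b \le u$. As $C[b]$ is unbounded, there is a $(z,w)$ in $C$ with $w \le_\zeta b$ and $z \not\preceq_i y$. This $w$ is as required, with witness $z$.

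\smallskip
{\sl Step 2: there is a $w \le u$ in $X \cap N$ with $u_i \not\preceq_i^{\h(w_0)} w_l$ for all $i \in J$ and $l<m$.}
Let $C'$ consist of all $((z_i)_{i \in J},w)$ such that $w \in X$, $\h(z_i)<\h(w_0)$ and $z_i \not\preceq_i w_l$, for all $i$ and $l$. Pick $\gamma<\delta_N$ so that $C'$ is based below $\gamma$.

For $i$ in $J$ the set $\{z : z \res \gamma=u_i \res \gamma\}$ is in $N$ and contains $u_i$, so it is not $0$-small in $D_i$. By Lemma~\ref{small}~(4) it has a countable unbounded subset, which we can take in $N$. As $D_i$ is directed, this subset has a member $z_i$ with $z_i \not\preceq_i u_l$ for all $l$. Thus $((z_i)_i,u) \in C'$. Take $((z_i')_i,w)$ below it in $C'$, with all heights less than $\gamma$. Then $z_i' \le z_i \res \gamma \le u_i$, so the $z_i'$ are the required witnesses.

\smallskip
We next arrange to keep witnesses when passing to a lower tuple. For $w$ in $X$, and a finite set $F$ of nodes of height less than $\h(w_0)$, let $X(w,F)$ be the set of $v$ in $X$ such that
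\[ \h(z)<\h(v_0) \quad \text{and} \quad (z \preceq_i v_l \iff z \preceq_i w_l) \]
for all $z \in F$, $i \in I \cup J$ and $l<m$. For $I' \subseteq I$, say $w$ is \emph{$I'$-free in $Y$} if for every $y$ there is a $v \le_\zeta w$ in $Y$ with $v_i \not\preceq_i^{\h(v_0)} y$ for all $i \in I'$. Let $X^{I'}$ be the set of $w$ in $X$ which are $I'$-free in every $X(w,F)$. Then $X^{I'} \in N$.

\smallskip
{\sl Step 3: $u \in X^{I'}$ for all $I' \subseteq I$.}
Since $\h(u_0)=\delta_N$, each $X(u,F)$ is a member of $N$ containing $u$. So it suffices to show that $u$ is $I'$-free in every $X \in N$ containing $u$. We use induction on $|I'|$. The empty case is trivial. Let $I'=I'' \cup \{i\}$, where $i \notin I''$, and fix $y$. By the inductive hypothesis $u \in X^{I''}$. Step~1, applied to $X^{I''}$, gives $w \le_\zeta u$ in $X^{I''}$ and a witness $z$ for the co-ordinate $i$. Now $w$ is $I''$-free in $X(w,\{z\})$. The resulting $v \le_\zeta w$ serves for $I''$, and $z$ shows that it serves for $i$.

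\smallskip
To finish, apply Step~2 to $X^I$. We get $w \le u$ in $X^I \cap N$, and a finite set $F$ of witnesses. As $w$ is $I$-free in $X(w,F)$, this set has a member $v \le_\zeta w$ satisfying (2). It satisfies (1), it satisfies (3) because of $F$, and it is in $N$ because its heights are bounded by those of $w$.
\end{proof}

\subsection{Good Models}
To keep the $E_\xi$'s distinct we preserve a property of individual models. Call a model $N$ \emph{good} if, whenever $X \in N$ and $u \in X \subseteq S^m$, the following hold.

\smallskip
(G1) There is a $u'$ in $X \cap N$ with $u' \le u$.

(G2) If $u_0=t_{\delta_N}$, $\zeta \in N \cap \eta$ and $y \in S$, then there is a $u'$ in $X \cap N$ with $u' \le_\zeta u$ and $u_0' \not\le_{\zeta+1} y$.

\begin{lemma}\label{good}
(1) If $N$ is good then, for all $\zeta \in N \cap \eta$, the node $t_{\delta_N}$ is $\zeta$-generic over $N$ in $E_{\zeta+1}$. In particular $E_{\zeta+1} \not\le_T E_\zeta$.

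(2) Under (R), every model with this genericity property is good.
\end{lemma}
\begin{proof}
Write $t=t_{\delta_N}$. For (1) suppose $t \in Y \in N$, where $Y$ is $\zeta$-small in $E_{\zeta+1}$ by way of $g \in N$. Let $y$ bound $\{d \in Y : g(d) \le_\zeta g(t)\}$ in $E_{\zeta+1}$. Then (G2) fails for the graph of $g$ and $u=(t,g(t))$. For the last statement take $Y=S$.

For (2), (G1) follows from (R), and (G2) is Lemma~\ref{sep} with $k=1$, applied to $\{(v_0,v) : v \in X\}$.
\end{proof}

\begin{prop}\label{suslin}
If $S$ is Suslin then (R) holds and every model is good.
\end{prop}
\begin{proof}
Fix a model $N$, and write $\delta=\delta_N$ and $t=t_\delta$. We use the following fact.

\smallskip
($\ast$) If $Z \in N$, and every proper restriction of $t$ has an extension in $Z$, then some proper restriction of $t$ is in $Z$.
\smallskip

To see this, take in $N$ a maximal antichain of the tree, each of whose members either is in $Z$ or has no extension in $Z$. It is countable, so it is contained in $N$, and hence contains a proper restriction of $t$.

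For (R) it suffices to verify (G1) for every $N$. Let $u \in X \in N$ and $L=\{l : u_l \notin N\}$. We may assume $L \ne \emptyset$. Pick $\gamma<\delta$ so that $u_l$ agrees with $t$ on $[\gamma,\delta)$ for all $l$ in $L$. Let $Z$ be the set of nodes $s$ for which there is a $v$ in $X$ with $v_l=u_l$ for $l \notin L$, and, for $l \in L$,
\[ v_l \res \gamma=u_l \res \gamma, \quad \h(v_l) \le \h(s), \quad v_l(\alpha) \le s(\alpha) \text{ for } \gamma \le \alpha<\h(v_l). \]
Then $Z \in N$. Taking $v=u$ and using coherence, we see that $t$ has an extension in $Z$. So by ($\ast$) a proper restriction of $t$ is in $Z$. The corresponding $v$ is in $N$, and $v \le u$.

It remains, by Lemma~\ref{good}, to show that $t$ is $\zeta$-generic over $N$ in $E_{\zeta+1}$ for $\zeta \in N \cap \eta$. Suppose $t \in Y \in N$, where $Y$ is $\zeta$-small by way of $g \in N$. We may assume $\h(g(d)) \ge \h(d)$ for all $d$. Let $a=g(t)$, and let $y$ bound $\{d \in Y : g(d) \le_\zeta a\}$ in $E_{\zeta+1}$. Both $a$ and $y$ have height at least $\delta$. Pick $\gamma<\delta$ so that $a$, $y$ and $t$ agree on $[\gamma,\delta)$. Put $C=B_{\zeta+1} \setminus (B_\zeta \cup \gamma)$. As $C$ is uncountable, ($\ast$) shows that $t(\alpha)=1$ for cofinally many $\alpha$ in $C \cap \delta$.

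Let $Z$ now be the set of nodes $s$ for which there are $d \in Y$ and $\alpha \in C \cap \h(d)$ such that
\begin{gather*}
g(d) \res \gamma=a \res \gamma, \quad \h(g(d)) \le \h(s), \quad d(\alpha)=1, \quad s(\alpha)=0, \quad \text{and} \\
g(d)(\beta) \le s(\beta) \text{ for all } \beta \in B_\zeta \cap [\gamma,\h(g(d))).
\end{gather*}
Again $Z \in N$. Given $\alpha$ in $C \cap \delta$ with $t(\alpha)=1$, change $a$ so that it agrees with $t$ below $\gamma$ and is $0$ at $\alpha$. The result extends $t \res \alpha$, and is in $Z$ (take $d=t$). By ($\ast$), some proper restriction of $t$ is in $Z$. For the corresponding $d$ and $\alpha$ we have $g(d) \le_\zeta a$, while $d(\alpha)=1$ and $y(\alpha)=t(\alpha)=0$. So $d \not\le_{\zeta+1} y$, contrary to the choice of $y$.
\end{proof}

\section{Tukey Structure of Directed Sets of Size $\aleph_1$}\label{Struct}

\subsection{Adding a Tukey Map}\label{onestep}
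Throughout this subsection assume (R) and $2^{\aleph_1}=\aleph_2$. A \emph{task} is a pair $(D,\xi)$, where $D=(S,\preceq)$ is directed and $1 \le \xi \le \eta+1$, such that

(i) $D$ is not a countable union of sets each of which is $\zeta$-small for some $\zeta<\xi$, and

(ii) if $\xi \le \eta$ then $\preceq$ extends $\le$.

\noindent Fix a task. We define a forcing $\PP=\PP(D,\xi)$ which makes $E_\xi \le_T D$.

Let $\A$ be the structure $(H(\omega_2),\in,\lhd)$, where $\lhd$ is a well order of type $\omega_2$, with constants for $S$, $(t_\alpha)_\alpha$, $(B_\zeta)_\zeta$, $D$ and $\xi$. A node is \emph{generic} over a countable $M \prec \A$ if it is $\zeta$-generic over $M$ in $D$ for all $\zeta<\xi$.

Suppose $\pi : M \to M^*$ is an isomorphism between countable elementary substructures of $\A$. It is unique, and it fixes every hereditarily countable member of $M$, so $\delta_M=\delta_{M^*}$. It also fixes each $x$ in $M \cap M^*$. Indeed the $\lhd$-least map of $\omega_1$ onto $\{x' : x' \unlhd x\}$ is in both structures, so they contain the same predecessors of $x$. If $K \in M$ is a countable elementary substructure of $\A$, then so is $\pi(K)=\pi[K]$, and it is isomorphic to $K$. A node in $M$ is generic over $K$ if and only if it is generic over $\pi(K)$.

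A condition in $\PP$ is a pair $p=(\NN_p,f_p)$ satisfying the following.

\smallskip
(P1) $\NN_p$ is a finite set of countable elementary substructures of $\A$. Let $L_p$ be the set of their levels. Members of the same level are isomorphic. Each member not of the top level is an element of some member of the next level.

(P2) $f_p$ is a function on $L_p$. Each $f_p(\gamma)$ is either the symbol $\ast$ or a pair $(e,d)$ of nodes, called a \emph{pair of $p$}. In the latter case $d$ is generic over every member of $\NN_p$ of level $\gamma$, and the heights of $e$ and $d$ are less than every level in $L_p$ above $\gamma$.

(P3) If $\xi \le \eta$, then for all pairs $(e,d)$ and $(\bar e,\bar d)$ of $p$, and all $\gamma$ in $L_p \cup \{\omega_1\}$,
\[ d \preceq^\gamma \bar d \quad \text{implies} \quad e \res \gamma \le_\xi \bar e \res \gamma. \]

We put $q \le p$ ($q$ is stronger) if $\NN_q \supseteq \NN_p$ and $f_q \supseteq f_p$. When $\xi=\eta+1$ we require in addition that $d \not\preceq \bar d$ whenever $(\bar e,\bar d)$ is a pair of $p$ and $(e,d)$ is a pair of $q$ but not of $p$. (In this case the first co-ordinates play no role.)

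Observe that if $p \in M \prec \A$, where $M$ is countable, then adding $M$ to $\NN_p$, with value $\ast$ at $\delta_M$, gives a condition below $p$.

\begin{lemma}\label{dense}
If $\PP$ preserves $\omega_1$ then it forces $E_\xi \le_T D$.
\end{lemma}
\begin{proof}
Take a condition $p$ and nodes $e_0$ and $d_0$. We extend $p$ by a pair $(e,d)$ with $e_0 \le e$ and $d_0 \preceq d$, at an arbitrarily high level. Let $M \prec \A$ be any countable substructure containing $p$. Choose $e$ which is $\le$-above $e_0$ and the first co-ordinates of all pairs of $p$.

By (i) and Lemma~\ref{small}~(4), $D$ has a countable unbounded subset, and every member of $\NN_p$ contains one. So, if $p$ has any pairs, there is a $z$ of height less than $\min L_p$ such that $z \not\preceq \bar d$ for all pairs $(\bar e,\bar d)$ of $p$. Increasing $d_0$, assume $z \preceq d_0$. By (i) and Lemma~\ref{small}~(2), the nodes which are not generic over $M$ are not cofinal in $D$. So we can choose a generic $d \succeq d_0$.

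Add $M$ to $p$, with value $(e,d)$. In (P3), comparisons of an old pair with the new one have a true conclusion, by the choice of $e$. Comparisons of the new pair with an old one have a false hypothesis, because of $z$. For two old pairs, (P3) at $\delta_M$ is the same as at $\omega_1$. So we have a condition. It extends $p$, since $d$ is not below any member of $D \cap M$.

Let $\Gamma$ be the set of all pairs of conditions in a generic filter. Suppose $\xi \le \eta$. Send each $e_0$ to some $d$ such that $(e,d) \in \Gamma$ for some $e \ge e_0$. Given $y$, pick $(\bar e,\bar d)$ in $\Gamma$ with $y \preceq \bar d$. By (P3) for $\gamma=\omega_1$, every $e_0$ which is sent below $y$ satisfies $e_0 \le_\xi \bar e$. So this is a Tukey map.

Suppose $\xi=\eta+1$. The second co-ordinates of members of $\Gamma$ form an uncountable cofinal subset of $D$. By the definition of extension, each has only finitely many others below it. So $D$ does not have calibre $(\omega_1,\omega)$, and Lemma~\ref{basic} applies.
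\end{proof}

We turn to amalgamation. Let $q$ be a condition and $M \in \NN_q$. Put $\delta=\delta_M$, and suppose $f_q(\delta)=\ast$. Let $L=L_q \cap \delta$, and let $(e_1,d_1), \ldots, (e_k,d_k)$ be the pairs of $q$ at levels above $\delta$, in increasing order of level. Let $\Pi$ be the set of isomorphisms from $M$ onto members of $\NN_q$ of level $\delta$, and put
\[ Z=\{K \in M : \pi(K) \in \NN_q \text{ for some } \pi \in \Pi\}. \]
This is a finite set, with members of every level in $L$. Choose a finite $W \subseteq S \cap M$ containing a witness to each true statement $d \not\preceq^\gamma \bar d$, where $\gamma \in L \cup \{\delta\}$ and $d$, $\bar d$ are second co-ordinates of pairs of $q$.

A \emph{copy} of $q$ is a condition $q'$, with a distinguished level $\delta'$, such that:

\smallskip
(C1) $L_{q'} \cap \delta'=L$, the functions $f_{q'}$ and $f_q$ agree on $L$, and each member of $\NN_{q'}$ with level in $L$ is isomorphic to a member of $Z$;

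(C2) $f_{q'}(\delta')=\ast$, and $Z \cup W$ is a subset of some member of $\NN_{q'}$ of level $\delta'$;

(C3) $q'$ has $k$ pairs at levels above $\delta'$, say $(e_1',d_1'), \ldots, (e_k',d_k')$ in increasing order of level, and for all $i$, all $\gamma \in L$ and all $z \in W$,
\[ e_i' \res \gamma=e_i \res \gamma \quad \text{and} \quad (z \preceq d_i' \iff z \preceq d_i). \]

The set of copies is definable from $\PP$ and finitely many members of $M$. Also $q$ is a copy of itself, with $\delta'=\delta$.

\begin{lemma}\label{amalg}
A copy $q' \in M$ is compatible with $q$ in each of the following cases.

(1) $\xi=\eta+1$, and $d_i' \not\preceq \bar d$ for all $i$ and all pairs $(\bar e,\bar d)$ of $q$.

(2) $\xi \le \eta$, and $d_i \not\preceq^{\delta'} d_l'$ and $e_i' \le_\xi e_i$ for all $i$ and $l$.

(3) $\xi \le \eta$, and $d_i \not\preceq^{\delta'} d_l'$ and $d_i' \not\preceq^{\delta'} d_l$ for all $i$ and $l$.
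\end{lemma}
\begin{proof}
Define $r$ by $f_r=f_q \cup f_{q'}$ and $\NN_r=\NN_q \cup \{\pi(K) : K \in \NN_{q'}, \ \pi \in \Pi\}$. As $\Pi$ contains the identity, $\NN_{q'} \subseteq \NN_r$. Call a member of $L_r \cup \{\omega_1\}$ \emph{low} if it is in $L$, \emph{middle} if it is in $[\delta',\delta)$, and \emph{high} otherwise.

Members of $\NN_r$ of the same level are isomorphic, by (C1). Suppose $K \in \NN_q$ has the largest low level. Then $K=\pi(K_0)$ for some $\pi \in \Pi$ and $K_0 \in Z$, so by (C2) $K$ is an element of a member of $\NN_r$ of level $\delta'$. If $K$ is of top level in $\NN_{q'}$, then $\pi(K)$ is an element of the range of $\pi$. The other instances of (P1) are inherited from $q$ and $q'$. (P2) holds since $q' \in M$ and isomorphisms preserve genericity.

In case (1) nothing more is needed for $r$ to be a condition. It extends $q$ by hypothesis. Each $d_i$ is generic over a structure which includes $M$, so it is not below any member of $D \cap M$. Hence $r$ also extends $q'$.

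In cases (2) and (3) we must check (P3), for $(e,d)$, $(\bar e,\bar d)$ and $\gamma$.

{\sl Both are pairs of $q$.} Only middle $\gamma$ are new. Members of $W$ have height less than $\delta'$, so $d \preceq^\gamma \bar d$ implies $d \preceq^\delta \bar d$. Hence $e \res \delta \le_\xi \bar e \res \delta$, and we restrict to $\gamma$.

{\sl Both are pairs of $q'$.} Only high $\gamma$ are new, and for these (P3) says the same as for $\omega_1$.

{\sl They are $(e_i,d_i)$ and $(e_l',d_l')$, in this order.} If $\gamma \ge \delta'$ then $d_i \not\preceq^\gamma d_l'$ by hypothesis. If $\gamma$ is low and $d_i \preceq^\gamma d_l'$, then $d_i \preceq^\gamma d_l$, by (C3) and the choice of $W$. So $e_i \res \gamma \le_\xi e_l \res \gamma=e_l' \res \gamma$.

{\sl They are $(e_i',d_i')$ and $(e_l,d_l)$, in this order.} Low $\gamma$ are handled as in the previous paragraph. Suppose $\gamma \ge \delta'$ and $d_i' \preceq^\gamma d_l$. This is impossible in case (3), so we are in case (2). By (C3), a witness in $W$ to $d_i \not\preceq^\delta d_l$ would also witness $d_i' \not\preceq^\gamma d_l$. Hence $d_i \preceq^\delta d_l$, and so
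\[ e_i' \le_\xi e_i \res \delta \le_\xi e_l \res \delta \le_\xi e_l. \]
Now restrict to $\gamma$.
\end{proof}

From now on $\theta$ is a sufficiently large regular cardinal. A forcing \emph{preserves good models} if, for each good $N \prec H(\theta)$ containing the forcing, every condition in $N$ has an $N$-generic extension which forces $N[\dot G]$ to be good.

\begin{prop}\label{proper}
Let $N \prec H(\theta)$ be a model containing $\PP$ and $\A$, and put $M=N \cap H(\omega_2)$. Let $p$ be a condition with $M \in \NN_p$ and $f_p(\delta_N)=\ast$. Then $p$ is $N$-generic, and if $N$ is good then $p$ forces that $N[\dot G]$ is good.

Hence $\PP$ is proper and preserves good models.
\end{prop}
\begin{proof}
Write $\delta=\delta_N$. Let $O \in N$ be dense and open, and let $\dot X \in N$ name a subset of $S^m$. Suppose $q \le p$ is in $O$ and forces $u \in \dot X$. We find a $q'$ in $O \cap N$, compatible with $q$, which forces $u' \in \dot X$ for some $u'$ in $N$ as required by (G1). If $N$ is good, $u_0=t_\delta$, and $\zeta \in N \cap \eta$ and $y$ are given, we do the same for (G2). The first statement, with $\dot X$ naming $S$, shows that $p$ is generic. The two together then give goodness, by density.

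When treating (G1) put $\zeta=\eta$. When treating (G2) recall that $u_0$ is $\zeta$-generic over $M$ in $E_{\zeta+1}$, by Lemma~\ref{good}. Use the notation introduced before Lemma~\ref{amalg}. By (P1), at the level of $(e_i,d_i)$ there is an $M_i$ in $\NN_q$ with $M \in M_i$. It includes $M \cup \{t_\delta,d_1, \ldots, d_{i-1}\}$, and $d_i$ is generic over it, and so over $M$.

{\sl Suppose $\xi=\eta+1$.} Let $X$ consist of all $(u_0',d_1', \ldots, d_k',u')$ arising from a copy $q' \in O$ and a tuple $u'$ which $q'$ forces into $\dot X$. For (G1) omit the first entry. Then $X \in M$, and $q$ and $u$ contribute a member of $X$. Apply Lemma~\ref{sep} over $M$, using the model $M$ for $u_0$ and $M_i$ for $d_i$. We obtain a member of $X \cap M$ such that $u' \le_\zeta u$, no $d_i'$ is below a given upper bound for the second co-ordinates of the pairs of $q$, and, for (G2), $u_0' \not\le_{\zeta+1} y$. By elementarity it arises from a copy $q'$ in $N$, and then $q' \in M$. Lemma~\ref{amalg}~(1) applies.

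{\sl Suppose $\xi \le \eta$.} Let $X$ consist of all
\[ (t_{\delta'},d_1', \ldots, d_k',e_1', \ldots, e_k',u') \]
arising in the same way. Again $X \in M$. Apply Lemma~\ref{two} to the member of $X$ contributed by $q$ and $u$, as follows. The set $J$ consists of the co-ordinates carrying the $d_i$, with the order $\preceq$. If $\zeta<\xi$ then these co-ordinates are also put in $I$. For (G2) we put in $I$, as well, the co-ordinate carrying $u_0$, with the order $\le_{\zeta+1}$. The node to be avoided is a $\le$-upper bound for $d_1, \ldots, d_k$ and, for (G2), $y$.

The resulting tuple arises from a copy $q'$ in $M$. By (1) and (2) of Lemma~\ref{two}, $u'$ is as required. By (3), $d_i \not\preceq^{\delta'} d_l'$ for all $i$ and $l$. If $\zeta \ge \xi$ then (1) gives $e_i' \le_\xi e_i$, and Lemma~\ref{amalg}~(2) applies. If $\zeta<\xi$ then (2) gives $d_i' \not\preceq^{\delta'} d_l$, and Lemma~\ref{amalg}~(3) applies.

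For the last sentence of the proposition, note that $\A$ is the union of the structures occurring in conditions. So any $N$ containing $\PP$ contains $\A$, and any condition in $N$ can be extended by $M$, with value $\ast$.
\end{proof}

The next property implies Shelah's $\aleph_2$-properness isomorphism condition, or $\aleph_2$-p.i.c.\ \cite[VIII.2.1]{Sh}, which demands it only for certain pairs of models.

\begin{lemma}\label{pic}
Let $N_0, N_1 \prec H(\theta)$ be countable and contain $\PP$. Let $h : N_0 \to N_1$ be an isomorphism fixing $N_0 \cap N_1$ pointwise. Then for each $p \in \PP \cap N_0$ there is an $N_0$-generic $q \le p, h(p)$ which forces, for all $r \in \PP \cap N_0$, that $r \in \dot G$ if and only if $h(r) \in \dot G$.
\end{lemma}
\begin{proof}
As $h$ fixes $\A$, it restricts to an isomorphism between the substructures $M_i=N_i \cap H(\omega_2)$. Let $\delta$ be their level. Note that $f_{h(p)}=f_p$. Put $\NN_q=\NN_p \cup \NN_{h(p)} \cup \{M_0,M_1\}$ and $f_q=f_p \cup \{(\delta,\ast)\}$. Then $q$ extends $p$ and $h(p)$, and it is $N_0$-generic by Proposition~\ref{proper}.

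Suppose $r \in \PP \cap N_0$ and $s \le q,r$. For each $K$ in $\NN_r$ choose a chain $K=K_0 \in K_1 \in \cdots \in K_n$ in $\NN_s$, through consecutive levels and ending at level $\delta$. Let $\pi : K_n \to M_1$ be the isomorphism, and add $\pi(K_0), \ldots, \pi(K_{n-1})$ to $\NN_s$. This produces a condition $s' \le s$. The isomorphism of $K_n$ with $M_0$ fixes $K$, since $K$ belongs to both, and so $\pi(K)=h(K)$. Thus $s' \le h(r)$. Hence $q$ forces that $r \in \dot G$ implies $h(r) \in \dot G$. The converse is symmetric.
\end{proof}

\subsection{Iteration}
We use Shelah's theorem \cite[VIII.2.4]{Sh} that, under CH, a countable support iteration of length at most $\omega_2$ of proper forcings with the $\aleph_2$-p.i.c.\ has the $\aleph_2$-chain condition. We also need the following.

\begin{lemma}\label{iterate}
A countable support iteration of proper forcings which preserve good models also preserves good models.
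\end{lemma}
\begin{proof}
Let $(\PP_\alpha)_{\alpha \le \lambda}$ be the iteration, and let $N \prec H(\theta)$ be a good model containing it. Call a condition in $\PP_\alpha$ \emph{suitable} if it is $N$-generic and forces $N[\dot G_\alpha]$ to be good. As in the usual proof that properness is preserved (see \cite{Abr}), we establish the following by induction on $\beta \in N$, $\beta \le \lambda$.

\smallskip
{\sl Let $\alpha \in N$, $\alpha \le \beta$, let $q \in \PP_\alpha$ be suitable, and let $\dot p$ be a $\PP_\alpha$-name which $q$ forces to be a member of $\PP_\beta \cap N$ with $\dot p \res \alpha \in \dot G_\alpha$. Then there is a suitable $r \in \PP_\beta$, with $r \res \alpha=q$, which forces $\dot p \in \dot G_\beta$.}
\smallskip

Successor steps follow from the hypothesis on the iterands. Let $\beta>\alpha$ be a limit. Take $\alpha=\alpha_0<\alpha_1<\cdots$ in $N$, cofinal in $N \cap \beta$, and list the dense open subsets of $\PP_\beta$ in $N$ as $(O_n)_n$. A \emph{target} is a set of one of the forms
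\[ \{u' \in S^m \cap N : u' \le u\} \quad \text{or} \quad \{u' \in S^m \cap N : u' \le_\zeta u \text{ and } u_0' \not\le_{\zeta+1} y\}, \]
where $u \in S^m$, $y \in S$ and $\zeta \in N \cap \eta$. It depends only on $\zeta$, $u \res \delta_N$ and $y \res \delta_N$, so there are just countably many targets. List as $(\dot X_n,T_n)_n$ all pairs consisting of a $\PP_\beta$-name in $N$ for a subset of some $S^m$, and a target.

Starting from $q_0=q$ and $\dot p_0=\dot p$, we construct suitable $q_n \in \PP_{\alpha_n}$, and names $\dot p_n$ related to $q_n$ as $\dot p$ is to $q$. Work in an extension by a $G_{\alpha_n}$ containing $q_n$. If possible, choose $p' \le p_n$ in $N$, with $p' \res \alpha_n \in G_{\alpha_n}$, which forces a specific member of $T_n$ into $\dot X_n$. Otherwise let $p'=p_n$. By genericity there is a $p_{n+1} \le p'$ in $O_n \cap N$ with $p_{n+1} \res \alpha_n \in G_{\alpha_n}$. This describes $\dot p_{n+1}$. The inductive hypothesis, applied to $q_n$ and $\dot p_{n+1} \res \alpha_{n+1}$, gives $q_{n+1}$. Let $r=\bigcup_n q_n$, with trivial values on the remaining co-ordinates. As in the usual proof, $r$ forces every $\dot p_n$ into $\dot G_\beta$, and so is $N$-generic.

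Let $G_\beta$ contain $r$. An instance of (G1) or (G2) for $N[G_\beta]$ concerns a set $X$ and a member $u$, and asks that $X$ meet a certain target. Take $n$ so that $\dot X_n$ names $X$ and $T_n$ is this target. Let $X'$ be the set of all $v$ which are forced into $\dot X_n$ by some $p' \le p_n$ with $p' \res \alpha_n \in G_{\alpha_n}$. Then $u \in X' \in N[G_{\alpha_n}]$. Since $N[G_{\alpha_n}]$ is good, there is a $v$ in $X' \cap T_n$. By elementarity and genericity, a corresponding $p'$ can be found in $N$. So the first alternative occurred at stage $n$, and $X$ meets $T_n$.
\end{proof}

\subsection{The Number of Cofinal Types}

\begin{theorem}\label{main}
Assume $\diamondsuit$ and $2^{\aleph_1}=\aleph_2$. Let $1 \le \eta \le \omega_1$, and define the $E_\xi$ from a coherent Suslin tree. Then there is a proper, $\aleph_2$-cc forcing extension in which $2^{\aleph_1}=\aleph_2$ and the following hold.

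(1) $E_0 \te \omega \times \omega_1$, $E_{\eta+1}=\fin$, and $E_\zeta <_T E_\xi$ whenever $\zeta<\xi \le \eta+1$.

(2) Every directed set of cofinality at most $\aleph_1$ either is Tukey equivalent to $1$, $\omega$, $\omega_1$ or some $E_\xi$, or is a Tukey least upper bound of $\{E_\zeta : \zeta<\lambda\}$ for some limit ordinal $\lambda \le \eta$.
\end{theorem}
\begin{proof}
Form a countable support iteration $(\PP_\alpha)_{\alpha \le \omega_2}$. At each stage a bookkeeping function offers a name for a pair $(D,\xi)$, where $D$ is a binary relation on $S$ and $\xi \le \eta+1$. We force with $\PP(D,\xi)$ if this pair is a task, and trivially if not.

We check by induction that each $\PP_\alpha$ forces (R) and $2^{\aleph_1}=\aleph_2$, so that Section~\ref{onestep} applies at the next stage. By Proposition~\ref{proper} and Lemma~\ref{iterate}, $\PP_\alpha$ is proper and preserves good models. In the ground model every model is good (Proposition~\ref{suslin}). So, by density, any given subset of $S^m$ in the extension, and any given $\zeta<\eta$, belong to a good model. Now (G1) yields (R). By Lemma~\ref{pic} and CH, $\PP_\alpha$ is $\aleph_2$-cc. The iterands have size at most $\aleph_2$, and $\aleph_2^{\aleph_1}=\aleph_2$. Hence $\PP_\alpha$ has a dense subset of size at most $\aleph_2$, and forces $2^{\aleph_1}=\aleph_2$.

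It follows too that every pair $(D,\xi)$ in the final extension appears at an intermediate stage, and that the bookkeeping can be arranged to offer it at a later stage. Work now in the final extension.

{\sl For (1):} Every $\zeta<\eta$ is in a good model, so $E_\zeta <_T E_{\zeta+1}$ by Lemma~\ref{good}. Lemmas~\ref{cal} and~\ref{basic} give $E_\eta <_T E_{\eta+1}$.

{\sl For (2):} Tukey maps, and maps showing that a set is small, remain such in forcing extensions. So a task $(D,\xi)$ of the final extension was a task when it was offered, and by Lemma~\ref{dense} we have
\begin{equation}
E_\xi \le_T D \quad \text{for every task } (D,\xi). \tag{$\dagger$}
\end{equation}

Let $D$ have cofinality at most $\aleph_1$, and not be equivalent to $1$, $\omega$ or $\omega_1$. Then $E_0 \le_T D \le_T E_{\eta+1}$. Passing to a cofinal subset of size $\aleph_1$, we may suppose that the underlying set of $D$ is $S$. If $D \not\le_T E_\eta$ then $(D,\eta+1)$ is a task, by Lemma~\ref{small}, and so $D \te E_{\eta+1}$.

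Suppose $D \le_T E_\eta$. By Lemma~\ref{coarser} we may assume that the order of $D$ extends $\le$. Unless $D \te E_\eta$, there is a least $\xi \le \eta$ with $E_\xi \not\le_T D$, and $\xi \ge 1$. By ($\dagger$), $(D,\xi)$ is not a task. So $D$ is a countable union of sets, each $\zeta$-small for some $\zeta<\xi$. By Lemma~\ref{small}~(1) and~(3), $D \le_T P$ whenever $P$ is Tukey above every $E_\zeta$ with $\zeta<\xi$. Thus $D$ is a least upper bound of these $E_\zeta$. If $\xi=\zeta+1$, this says that $D \te E_\zeta$.
\end{proof}

In each of these models the types above $\omega \times \omega_1$ are well ordered, and $E_\eta$ is the largest type of size $\aleph_1$ with calibre $(\omega_1,\omega)$.

\begin{cor}\label{count}
Let $\kappa$ be an integer with $\kappa \ge 6$, or $\aleph_0$, or $\aleph_1$. If ZFC is consistent, then it is consistent that $2^{\aleph_1}=\aleph_2$ and there are exactly $\kappa$ cofinal types of directed sets of size at most $\aleph_1$.
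\end{cor}
\begin{proof}
Apply Theorem~\ref{main} over $\mathbb{L}$. For finite $\kappa$ take $\eta=\kappa-5$. There are no limit ordinals to consider, so the types are those of $1$, $\omega$, $\omega_1$ and $E_0, \ldots, E_{\eta+1}$, and these number $\eta+5$. For $\kappa=\aleph_0$ take $\eta=\omega$, and for $\kappa=\aleph_1$ take $\eta=\omega_1$. The $E_\xi$'s give $\kappa$ types, and each limit $\lambda \le \eta$ contributes at most one more.
\end{proof}

Finally we return to compact sets.

\begin{cor}
For each $\kappa$ as in Corollary~\ref{count}, it is consistent that there are exactly $\kappa$ Tukey equivalence classes of $\K(X)$'s, where $X$ is a locally compact Hausdorff space of weight at most $\aleph_1$.
\end{cor}
\begin{proof}
It suffices to show that these classes are precisely the cofinal types of size at most $\aleph_1$. Given $X$, take a base of size at most $\aleph_1$ whose members have compact closure. The finite unions of these closures are cofinal in $\K(X)$.

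Conversely, let $D$ be directed, of size at most $\aleph_1$. The upward closed subsets of $D$ form a compact subspace of $2^D$. Let $X$ be this space with the empty set removed. The sets $K_d=\{x \in X : d \in x\}$ are compact and open, they cover $X$, and $K_d \subseteq K_{d'}$ if and only if $d \le d'$. So they are cofinal in $\K(X)$, and $\K(X) \te D$.
\end{proof}

\end{document}
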